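\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\SF}{\mathit{SF}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\SU}{\mathit{SU}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\hgt}{ht}

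\title[Homology cobordism modulo bounded volume]{On the quotient of the homology cobordism group by manifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integer homology cobordism group has a $\Z^\infty$ summand which survives, as a summand, in the quotient by all homology spheres whose simplicial volume is below any given bound. In particular, the quotients by the graph manifolds and by the Seifert fibered spaces have $\Z^\infty$ summands.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Theta^3_\Z$ be the group of oriented integer homology 3-spheres up to smooth homology cobordism. One would like to know how complicated a collection of manifolds must be in order to generate this group. Irreducible manifolds suffice, by work of Livingston \cite{Liv}, and so do hyperbolic manifolds, by work of Myers \cite{Mye}.

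Seifert fibered spaces do not suffice. Write $\Theta_{\SF}$ for the subgroup that they generate. Hendricks, Hom, Stoffregen and Zemke used involutive Heegaard Floer homology to find a copy of $\Z$ in $\Theta^3_\Z/\Theta_{\SF}$ \cite{HHSZ1}, and then a copy of $\Z^\infty$ \cite{HHSZ2}. Their examples are graph manifolds, and they asked whether the subgroup $\Theta_G$ generated by graph manifolds is all of $\Theta^3_\Z$; see also \cite{NST}. Recently Mares, Nozaki and Taniguchi \cite{MNT} showed that it is not. They proved that $S^3_{1/2}(5_2^*)$ minimizes simplicial volume in its homology cobordism class, and so is non-zero in $\Theta^3_\Z/\Theta_G$. In a related direction, F.~Lin \cite{Lin} studied the subgroups generated by hyperbolic manifolds with bounds on volume, injectivity radius and spectral gap.

Let $\Vol(Y)$ be the simplicial volume of $Y$ multiplied by the volume $v_3$ of the regular ideal tetrahedron. This is the total volume of the hyperbolic pieces of $Y$. For $V\ge 0$, let $\Theta_V$ be the subgroup generated by all homology spheres with $\Vol(Y)\le V$. Thus $\Theta_{\SF}\subseteq\Theta_G=\Theta_0\subseteq \Theta_V$. Our main result is the following.

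\begin{thm}\label{thm:main}
For every $V\ge 0$, the quotient $\Theta^3_\Z/\Theta_V$ has a direct summand isomorphic to $\Z^\infty$. The same holds for $\Theta^3_\Z/H$ for every subgroup $H\subseteq\Theta_V$, and in particular for $\Theta^3_\Z/\Theta_G$ and $\Theta^3_\Z/\Theta_{\SF}$.
\end{thm}

To our knowledge, it was not previously known that $\Theta^3_\Z/\Theta_G$ is infinite, that $\Theta^3_\Z/\Theta_{\SF}$ has an infinite-rank summand, or that $\Theta_V\neq\Theta^3_\Z$ for all $V$.

The summands are spanned by surgeries on two-bridge knots. Let $K(c_1,\dots,c_{2g})$ be the boundary of a linear plumbing of $2g$ unknotted annuli with framings $c_1,\dots,c_{2g}$, so that $K(1,1)$ is the left-handed trefoil. Call this knot \emph{admissible} if $g$ is odd, the $c_i$ are positive multiples of $g$ and are not all equal to $1$, and the determinant of the knot is prime. The first example is $K(1,2)=5_2$. Admissible knots are hyperbolic, and the volumes $\Vol(K)$ of their complements are unbounded (Lemma~\ref{lem:knots}).

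\begin{thm}\label{thm:explicit}
Let $K$ be admissible and let $0\le V<\frac12\Vol(K)$. There is an integer $N>0$ such that the manifolds
\[
Y_n=S^3_{-1/n}(K),\qquad n=N,2N,3N,\dots,
\]
form a basis of a direct summand of $\Theta^3_\Z/H$ for every subgroup $H\subseteq \Theta_V$.
\end{thm}

The same manifolds show that the volume norm on $\Theta^3_\Z/\Theta_G$ introduced in \cite{MNT} is unbounded, and grows linearly along certain cyclic subgroups.

\begin{thm}\label{thm:norm}
Let $K$ be admissible and let $\epsilon>0$. There is an integer $N>0$ such that, for all positive multiples $n$ of $N$ and all $k\in\Z$, every homology sphere $Y$ representing $k[Y_n]$ in $\Theta^3_\Z/\Theta_G$ satisfies
\[
\Vol(Y)\ge |k|\,(\Vol(K)-\epsilon).
\]
\end{thm}

Since $\Vol(Y_n)\le\Vol(K)$, this is sharp up to $\epsilon$.

We take from \cite{MNT} the idea of studying a flat $\SU(2)$ connection through the volumes of its Galois conjugates. There it is applied to the connection realizing the invariant $r_0$ of \cite{NST}, which is not additive. Here we build the volumes into the Chern--Simons filtration of the instanton complex, and extract a homomorphism
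\[
\Phi\colon\Theta^3_\Z\to\bigoplus_{\gamma}\Z .
\]
The indices $\gamma$ record an energy together with a family of volumes, and the coordinate of $\Phi(Y)$ at $\gamma$ vanishes when these volumes are large compared with $\Vol(Y)$. The proof has three steps.
\begin{enumerate}
\item We estimate the volumes of the Galois conjugates of all representations of $\pi_1(Y_n)$, and of their differences, using equidistribution of points of small height.
\item We attach an additive invariant to a vector space carrying two spectral sequences. This is modeled on the standard complexes and homomorphisms of Dai, Hom, Stoffregen and Truong \cite{DHST}, who first found a $\Z^\infty$ summand of $\Theta^3_\Z$, and on Rostovtsev's account of them \cite{Ros}.
\item We apply this invariant to the equivariant instanton complex of Daemi and Scaduto \cite{DS1}, and use the first step to find coordinates of $\Phi$ dual to the $Y_n$.
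\end{enumerate}

\begin{rem}
Our argument does not give an explicit value of $N$, and we do not know whether the factor $\frac12$ in Theorem~\ref{thm:explicit} can be removed. It also leaves open the question, raised in \cite{HHSZ2}, of whether surgeries on knots in $S^3$ generate $\Theta^3_\Z$.
\end{rem}

\subsection*{Organization}
Section~\ref{sec:background} collects the facts we need about volumes and singular instantons. The three steps above occupy Sections~\ref{sec:volumes}, \ref{sec:algebra} and~\ref{sec:phi} respectively. The theorems are proved at the end of Section~\ref{sec:phi}.

\section{Background on volumes and singular instanton homology}\label{sec:background}

\subsection{Volumes of representations}

Let $Y$ be a closed oriented 3-manifold and let $\rho\colon\pi_1(Y)\to \SL_2(\C)$ be a representation. Its volume $\vol(\rho)$ is the integral over $Y$ of the pull-back of the hyperbolic volume form by a $\rho$-equivariant map $\widetilde Y\to\mathbb H^3$. The volume is invariant under conjugation, satisfies $|\vol(\rho)|\le\Vol(Y)$, and is constant on each connected component of $\Hom(\pi_1(Y),\SL_2(\C))$; see \cite{Rez}.

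Let $\Aut(\C)$ be the group of all field automorphisms of $\C$. Let $\cB$ be the group of bounded functions $\Aut(\C)\to\R$, with the supremum norm $|\cdot|$. The \emph{label} of $\rho$ is the element
\[
\beta(\rho)\in\cB,\qquad \beta(\rho)(\sigma)=\vol(\sigma\circ\rho).
\]
The trivial representation has label $0$.

\begin{lem}\label{lem:label}
Labels have the following properties.
\begin{enumerate}
\item $|\beta(\rho)|\le\Vol(Y)$.
\item $\beta$ is constant on each connected component of $\Hom(\pi_1(Y),\SL_2(\C))$.
\item If $W$ is a compact oriented $4$-manifold, the labels of the restrictions of a representation of $\pi_1(W)$ to the oriented components of $\partial W$ sum to zero.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim is immediate, and the third is Stokes' theorem applied to each $\sigma\circ\rho$. For the second, the representation variety is defined over $\Q$, so $\sigma$ acts on it by a Zariski homeomorphism. A complex variety has the same connected components in the Zariski and classical topologies. Hence $\sigma$ permutes these components.
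\end{proof}

We also need volumes for knot groups. For non-vanishing holomorphic functions $f$ and $g$, put
\[
\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f .
\]
The next statement combines results of \cite[Section 4.5]{CCGLS}, \cite[Sections 2.5 and 4.4]{Dun} and \cite{Fra}. For continuity, see \cite{BBI} and the comparison of definitions in \cite{Kim}.

\begin{prop}\label{prop:cusped}
Let $K\subset S^3$ be a hyperbolic knot. There is a continuous, conjugation-invariant function $\vol$ on $\Hom(\pi_1(S^3\setminus K),\SL_2(\C))$ with the following properties.
\begin{enumerate}
\item $|\vol|\le\Vol(K)$. The values at a lift of the holonomy representation and at its complex conjugate are $\Vol(K)$ and $-\Vol(K)$.
\item If $\rho$ factors through a Dehn filling, then $\vol(\rho)$ is its volume as a representation of the closed manifold.
\item Consider an irreducible algebraic curve of representations through a lift of the holonomy, on which the meridian and longitude are upper triangular with upper left entries $M$ and $L$. Outside a finite set, $\vol$ is smooth on this curve and $d\vol$ is a constant multiple of $\eta(M,L)$.
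\end{enumerate}
\end{prop}

\subsection{Singular instanton homology}

Let $Y$ be a homology sphere and let $O\subset Y$ be an unknot in a small ball. We use the singular instanton complex of $(Y,O)$ from \cite{DS1}, which builds on \cite{KM}. The use of the unknot to study $Y$ itself is suggested in \cite[Remark 3.11]{ADHLP}. We work over $\Bbbk=\Q(z)$, with the local coefficients obtained by setting $T=z$ and $U=1$ in the notation of \cite{DS1}.

The critical set $\cR(Y)$ of the unperturbed Chern--Simons functional consists of the conjugacy classes of $\SU(2)$ representations of $\pi_1(Y\setminus O)=\pi_1(Y)*\Z$ which are traceless on the meridian. It has finitely many components. The unique reducible $\theta$ is isolated and non-degenerate, and is trivial on $\pi_1(Y)$. Every other point of $\cR(Y)$ restricts to an irreducible representation of $\pi_1(Y)$.

Choose a metric and a small generic perturbation, and let $C$ be the vector space spanned by the irreducible critical points. Daemi and Scaduto define a $\Z/4$-graded complex
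\[
\widetilde C(Y)=C\oplus C[1]\oplus\Bbbk\theta,\qquad
\widetilde d=\begin{pmatrix} d&0&0\\ v&-d&\delta_2\\ \delta_1&0&0\end{pmatrix},\qquad
\chi=\begin{pmatrix}0&0&0\\1&0&0\\0&0&0\end{pmatrix},
\]
in which $\theta$ has degree zero and $\widetilde d\chi+\chi\widetilde d=0$. On a tensor product, both $\widetilde d$ and $\chi$ act by the graded Leibniz rule.

We use two kinds of cobordism, which we call \emph{allowed}:
\begin{itemize}
\item a negative definite cobordism $W$ from $Y$ to $Y'$ with $H_1(W;\Z)=0$, containing the annulus $S$ traced out by $O$ along an arc;
\item the standard cobordism $W$ from $Y\sqcup Y'$ to $Y\#Y'$, or the one in the opposite direction, containing the standard pair of pants $S$.
\end{itemize}
Homology cobordisms are of the first kind. In both cases $S$ lies in a regular neighborhood of a properly embedded tree, and deleting this neighborhood does not change the fundamental group. A flat singular connection on $(W,S)$ therefore gives a representation of $\pi_1(W)$ extending those on the boundary components.

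\begin{thm}[{\cite[Sections 3, 6 and 7]{DS1}}]\label{thm:DS}
An allowed cobordism induces a grading-preserving chain map $\widetilde\lambda$ from the tensor product of the complexes of its incoming ends to that of its outgoing ends. This map commutes with $\chi$, and its entry between the reducible generators is $1$.

The entries of $\widetilde d$ and $\widetilde\lambda$ are counts of perturbed singular instantons, possibly subject to holonomy conditions, whose limits are the critical points underlying the given generators. The perturbations may be taken arbitrarily small. The identities above continue to hold when instantons are weighted by their topological energy.
\end{thm}

For cobordisms of the first kind, $(W,S)$ is a negative definite pair in the sense of \cite{DS1}. For those of the second kind, $\widetilde\lambda$ is one of the two maps in the connected sum theorem.

Let $\Sigma=\Sigma(2,3,5)=S^3_{-1}(K(1,1))$. By \cite[Theorem 5.1]{DS2}, the Fr\o yshov invariant of $\widetilde C(Y)$ over $\Bbbk$ is $4h(Y)$, where $h$ is the invariant of \cite{Fro}. We have $h(\Sigma)=1$, and a complex with positive Fr\o yshov invariant has $\delta_1\ne0$ \cite[Section 4]{DS1}. Hence
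\begin{equation}\label{eq:delta}
\delta_1\neq0\quad\text{in }\widetilde C(\Sigma).
\end{equation}

\section{Computation of the labels of $Y_n$}\label{sec:volumes}

\subsection{Admissible knots}

\begin{lem}\label{lem:knots}
An admissible knot $K(c_1,\dots,c_{2g})$ is hyperbolic, and its determinant is congruent to $-1$ modulo $4g$. There are admissible knots of arbitrarily large volume.
\end{lem}

\begin{proof}
The plumbing has a triangular Seifert matrix with diagonal entries $c_i$. The Alexander polynomial thus has degree $2g$ and leading coefficient $\prod c_i>1$. So the knot is a two-bridge knot which is not a torus knot, and is hyperbolic \cite{Men}.

The determinant is $p_{2g}$, where $p_0=1$, $p_1=2c_1$ and $p_k=2c_kp_{k-1}-p_{k-2}$. If $g$ divides each $c_i$, induction shows that $p_{2k-1}\equiv0\pmod{2g}$ and $p_{2k}\equiv(-1)^k\pmod{4g}$. This gives the congruence.

Now take $g\ge3$ odd, $c_i=g$ for $i<2g$, and $c_{2g}=gc$. Then $p_{2g}=(2gp_{2g-1})c-p_{2g-2}$. Consecutive $p_k$ are coprime and $p_{2g-2}$ is prime to $2g$. By Dirichlet's theorem, $p_{2g}$ is prime for some $c>0$. The continued fraction with subtractions $[2c_1,\dots,2c_{2g}]$ equals the ordinary continued fraction
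\[
[2c_1-1,\,1,\,2c_2-2,\,1,\dots,1,\,2c_{2g-1}-2,\,1,\,2c_{2g}-1].
\]
So the knot has a prime alternating diagram with $4g-1$ twist regions. By \cite{Lac}, its volume is at least $v_3(4g-3)/2$.
\end{proof}

For the rest of the paper we fix an admissible knot $K$ with determinant $p$, and write $w=\Vol(K)$ and $Y_n=S^3_{-1/n}(K)$.

\begin{lem}\label{lem:cobordisms}
For $n\geq1$ there is a negative definite cobordism with $H_1=0$ from $\Sigma$ to $Y_n$. For $1\le m<n$ there is a simply connected negative definite cobordism from $Y_m$ to $Y_n$.
\end{lem}

\begin{proof}
A $(-1)$-framed 2-handle attached along a small circle around the $i$-th band of the plumbing increases $c_i$ by one. This circle has linking number zero with the knot, so the resulting cobordism between $(-1)$-surgeries is negative definite. Since $K(1,1,0,\dots,0)=K(1,1)$, a sequence of such handles leads from $\Sigma$ to $Y_1$.

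A $(-1)$-framed 2-handle along the longitude $\lambda$ leads from $Y_m$ to $Y_{m+1}$. The fundamental group of this cobordism is the quotient of the knot group by $\mu\lambda^{-m}$ and $\lambda$, where $\mu$ is the meridian. This group is trivial.
\end{proof}

We recall Riley's description of the representations of the knot group \cite{Ril}. The group is generated by two meridians $\mu$ and $\mu'$. For $P=(M,u)\in\C^*\times\C$, the assignment
\[
\rho_P(\mu)=\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad
\rho_P(\mu')=\begin{pmatrix}M&0\\-u&M^{-1}\end{pmatrix}
\]
defines a representation exactly when $P$ lies on the curve $X=\{\phi=0\}$. Here $\phi\in\Z[M^{\pm1},u]$ is monic of degree $(p-1)/2$ in $u$, and $\phi(M,0)$ equals $\Delta_K(M^2)$ up to a unit. Every irreducible representation is conjugate to some $\rho_P$, and $M$ may be taken to be either eigenvalue of the meridian.

The matrix $\rho_P(\lambda)$ is upper triangular. Its upper left entry $L$ is a regular function on $X$ defined over $\Q$. We write $\vol(P)=\vol(\rho_P)$, and let $P_0\in X$ be a lift of the holonomy. Then $L(P_0)=\pm1$, and $L$ is non-constant near $P_0$ by Thurston's deformation theory.

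\begin{lem}\label{lem:irreducible}
The curve $X$ is irreducible over $\C$.
\end{lem}

\begin{proof}
The knot group surjects onto the binary dihedral group of order $4p$ in $\SU(2)$, with meridians going to traceless elements. The trace of $\rho_P(\mu\mu'^{-1})$ is $2+u$. Hence $\phi(i,u)$ has a root $2\cos(2\pi k/p)-2$ with $p\nmid k$. Since $p$ is prime, this number has degree $(p-1)/2$ over $\Q(i)$. Thus $\phi(i,u)$ is irreducible over $\Q(i)$, and so the monic polynomial $\phi$ is irreducible over $\Q$.

Suppose that $\phi$ has $e$ monic irreducible factors over $\overline\Q$. They are Galois conjugate. In particular they have the same degree in $u$, and their restrictions to $u=0$ have the same span in $M$. Hence $e$ divides both $(p-1)/2$ and $4g$. These numbers are coprime by Lemma~\ref{lem:knots}.
\end{proof}

\subsection{Galois conjugates}

Let $\hgt$ be the absolute logarithmic Weil height. A sequence of points in a variety is \emph{generic} if each proper closed subvariety contains only finitely many of its terms. We use two results about points of small height.

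\begin{itemize}
\item[(Y)] Let $Q_j\in X^k(\overline\Q)$ be a generic sequence such that $\hgt(L)\to0$ in each coordinate. If a classically open subset of $X^k$ contains a point at which $|L|=1$ in each coordinate, then it contains a Galois conjugate of $Q_j$ for all large $j$.
\item[(Z)] An irreducible curve in $\mathbb G_m^2$ over $\overline\Q$ which contains a sequence of distinct points with heights tending to zero is a translate of a subtorus by a torsion point.
\end{itemize}
Statement (Z) is Zhang's theorem \cite{Zha}. Statement (Y) is a case of Yuan's equidistribution theorem \cite[Theorem 3.1]{Yua}, as follows. Let $\overline X$ be the smooth projective model of $X$, which is geometrically irreducible by Lemma~\ref{lem:irreducible}. Pull back $\mathcal O(1,\dots,1)$, with its canonical adelic metric, by the finite map $L^{\times k}\colon\overline X{}^k\to(\mathbb P^1)^k$. This gives an ample semipositive bundle for which $\overline X{}^k$ has height zero. The Galois orbits of the $Q_j$ therefore equidistribute with respect to the normalized pull-back of Haar measure on $(S^1)^k$. The support of this measure is the full preimage of $(S^1)^k$.

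For earlier uses of heights in the study of Dehn fillings, see \cite{AJ}.

\begin{prop}\label{prop:gap}
Let $\epsilon>0$. There is an integer $N>0$ such that the following hold for every positive multiple $n$ of $N$ and all irreducible representations $\rho,\rho'\colon\pi_1(Y_n)\to\SL_2(\C)$.
\begin{enumerate}
\item $w-\epsilon<|\beta(\rho)|\le w$.
\item Either $\beta(\rho)=\beta(\rho')$ or $|\beta(\rho)-\beta(\rho')|>2w-\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\rho$ is conjugate to $\rho_P$, then $\beta(\rho)(\sigma)=\vol(\sigma P)$. The upper bound in (1) therefore follows from Proposition~\ref{prop:cusped}. If the proposition fails, there are integers $n_j$ divisible by $j!$ and points $P_j,P_j'\in X$, giving representations of $\pi_1(Y_{n_j})$, for which (1) or (2) fails. After passing to a subsequence, the same statement fails for every $j$.

No point $P$ occurs infinitely often among the $P_j$ or the $P'_j$. Otherwise $\rho_P(\mu)=\rho_P(\lambda)^{n_j}$ for infinitely many $j$. Then $\rho_P(\lambda)$ has finite order, and taking $j$ large gives $\rho_P(\mu)=I$, which is false.

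We have $M(P_j)=L(P_j)^{n_j}$. Since $L$ is non-constant, $M-L^{n_j}$ is a non-zero function on $X$ for large $j$, and then $P_j$ is algebraic. There are also constants $C_1$ and $C_2$ such that $\hgt(M)\le C_1\hgt(L)+C_2$ on $X(\overline\Q)$. Hence
\[
(n_j-C_1)\hgt(L(P_j))\le C_2,
\]
and so $\hgt(L(P_j))\to0$. The same holds for $P_j'$.

Apply (Y) with $k=1$ to the open set $\{\vol>w-\epsilon\}$, which contains $P_0$. This shows that (1) holds for large $j$. So it is (2) which fails.

Suppose first that the sequence $(P_j,P_j')$ is generic in $X^2$. The open set
\[
\{(P,P') : \vol(P)-\vol(P')>2w-\epsilon\}
\]
contains $(P_0,\overline{P_0})$. By (Y), the second alternative in (2) holds for large $j$, a contradiction.

We may therefore assume that all $(P_j,P_j')$ lie on an irreducible curve $\cZ\subset X^2$ defined over $\overline\Q$. Both projections of $\cZ$ are non-constant. Write $M,L$ and $M',L'$ for the functions on the two factors. By (Z), there are integers $q$ and $q'$, not both zero, with $L^q=L'^{q'}$ on $\cZ$. Raising to the power $n_j$ gives $M^q=M'^{q'}$ at $(P_j,P_j')$. So this identity also holds on all of $\cZ$.

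Fix $\sigma\in\Aut(\C)$. Both identities hold on $\sigma\cZ$, and so
\[
q^2\eta(M,L)=\eta(M^q,L^q)=q'^2\eta(M',L')
\]
there. By Proposition~\ref{prop:cusped}, there is a constant $c$ with
\[
q^2\vol(P)=q'^2\vol(P')+c\qquad\text{for all }(P,P')\in\sigma\cZ.
\]
Each projection of $\sigma\cZ$ misses only finitely many points of $X$. Hence $\vol(P)$ and $\vol(P')$ each have supremum $w$ and infimum $-w$ on $\sigma\cZ$. This forces $c=0$ and $q^2=q'^2\ne0$. Thus $\vol(\sigma P_j)=\vol(\sigma P_j')$ for every $\sigma$. This is the first alternative in (2), again a contradiction.
\end{proof}

\section{Tensor products of bispectral spaces}\label{sec:algebra}

This section is purely algebraic. Its results are analogues of the classification by standard complexes and of the homomorphisms $\phi_n$ in \cite{DHST}. Our complexes have a rank-one condition in only one direction, and their arrows have lengths in an arbitrary ordered group, so we give complete proofs. The method goes back to Gelfand and Ponomarev \cite{GP}. All vector spaces are finite-dimensional over $\Bbbk$ and $\Z/2$-graded.

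\subsection{Spectral sequences}

Let $G$ be a totally ordered abelian group.

\begin{define}
A \emph{$G$-spectral sequence} on $E$ consists of graded subquotients $E_a=Z_a/B_a$ of $E$ with odd differentials $d_a$, for $a\in G_{>0}$. We require that only finitely many $d_a$ are non-zero, and that $E_a$ is obtained from $E$ by taking homology successively with respect to the non-zero $d_{a'}$ with $a'<a$. Taking homology with respect to all of them gives $E_\infty=Z_\infty/B_\infty$. A \emph{morphism} is an even linear map which induces a chain map on every page.
\end{define}

The tensor product of two $G$-spectral sequences has pages $E_a\otimes E_a'$, with differentials given by the graded Leibniz rule.

It is convenient to view a spectral sequence as a flag. For $s\in(G\setminus\{0\})\cup\{\infty\}$, define subspaces $F_s^-\subseteq F_s^+$ of $E$ as follows, where $a>0$ and preimages are taken in $Z_a$:
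\[
(F^-_s,F^+_s)=
\begin{cases}
(B_a,\ \text{preimage of }\im d_a)& s=a,\\
(B_\infty,\ Z_\infty)& s=\infty,\\
(\text{preimage of }\ker d_a,\ Z_a)& s=-a.
\end{cases}
\]
Order the indices by $a\prec a'\prec\infty\prec-a'\prec-a$ for $0<a<a'$. Then $F_s^+\subseteq F_{s'}^-$ whenever $s\prec s'$. The non-zero quotients $Q_s=F_s^+/F_s^-$ are the successive quotients of a finite filtration of $E$.

For $s\ne\infty$, the differential $d_{|s|}$ or its inverse gives an odd isomorphism $\tau_s\colon Q_s\to Q_{-s}$, and $\tau_{-s}=\tau_s^{-1}$. An even linear map is a morphism if and only if it preserves every $F_s^\pm$ and commutes with every $\tau_s$.

Our examples are Bockstein spectral sequences. Let $\Lambda_G$ be the ring of finite $\Bbbk$-linear combinations of symbols $T^a$ with $a\in G_{\ge0}$. Let $\frm$ be the ideal spanned by the $T^a$ with $a>0$.

\begin{lem}\label{lem:bockstein}
Let $(C,\partial)$ be a finitely generated free $\Z/2$-graded complex over $\Lambda_G$. Then $H_*(C/\frm C)$ carries a $G$-spectral sequence with the following description: $e,e'\in Z_a$ and $d_a[e]=[e']$ if and only if $e$ and $e'$ have lifts $\tilde e,\tilde e'\in C$ with $\partial\tilde e=T^a\tilde e'$. This construction is natural for chain maps and respects tensor products. The dimension of $E_\infty$ is that of the homology of $C$ over the fraction field.
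\end{lem}

\begin{proof}
By clearing denominators, we see that the stated relation is unchanged if we localize at $\frm$. The localization is a valuation ring. Pivoting repeatedly on an entry of least valuation splits $C$ into rank-one complexes and complexes of the form $\partial y=T^ay'$.

The summands with $a=0$ are contractible. On a summand with $a>0$, the relation describes the spectral sequence whose only differential is $d_ay=y'$. The rank-one summands give $E_\infty$. Naturality is clear from the relation.

It suffices to check tensor products on pairs of summands. Suppose that $\partial y_i=T^{a_i}y_i'$ for $i=1,2$, with $0<a_1\le a_2$. Then
\[
\partial(y_1y_2)=T^{a_1}(y_1'y_2\pm T^{a_2-a_1}y_1y_2'),\qquad \partial(y_1y_2')=T^{a_1}y_1'y_2'.
\]
So $d_{a_1}$ is given by the Leibniz rule and has no homology, as required. The remaining cases are immediate.
\end{proof}

\subsection{Standard sequences}

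Fix a totally ordered abelian group $\Gamma$.

\begin{define}
A \emph{bispectral space} is a vector space $E$ with a $\Gamma$-spectral sequence, called the \emph{$T$-sequence}, and a $\Z$-spectral sequence, called the \emph{$x$-sequence}. We require that the last page $E^x_\infty$ of the $x$-sequence is one-dimensional and even. A \emph{local map} is a morphism of both sequences which is an isomorphism on $E^x_\infty$. Two bispectral spaces are \emph{locally equivalent} if there are local maps in both directions.
\end{define}

Tensor products of bispectral spaces are bispectral, and tensor products of local maps are local.

A \emph{line} in $E$ is a pair $\ell=(\ell^-\subset\ell^+)$ of graded subspaces with $\dim \ell^+/\ell^-=1$. Given a line and one of the two flags, let $s$ be the least index such that $\ell^+\cap F_s^+\not\subseteq\ell^-$. Then
\begin{equation}\label{eq:minimal}
\ell^+\cap F_s^-\subseteq\ell^-,
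\end{equation}
so the images of $\ell^\pm\cap F_s^+$ in $Q_s$ form a line whose quotient is isomorphic to $\ell^+/\ell^-$. If $s\ne\infty$, apply $\tau_s$ to these images and take preimages in $F_{-s}^+$. This produces a new line in $E$, of the opposite parity, lying between $F_{-s}^-$ and $F_{-s}^+$.

Start from the line $\ell_0=(B^x_\infty\subset Z^x_\infty)$. Apply the above procedure to $\ell_i$, using the $T$-flag when $i$ is even and the $x$-flag when $i$ is odd. Call the resulting index $s_i$ and the new line $\ell_{i+1}$. Stop when $s_i=\infty$.

\begin{lem}\label{lem:stop}
The process stops, and it does so at an even index $i=2r$.
\end{lem}

\begin{proof}
For odd $i$ the line $\ell_i$ is odd while $E^x_\infty$ is even, so $s_i\ne\infty$.

Call two lines $\ell$ and $\ell'$ \emph{separated} if $\ell^+\subseteq\ell'^-$ or $\ell'^+\subseteq\ell^-$. We show by induction on $i$ that $\ell_i$ and $\ell_j$ are separated whenever $i<j$ have the same parity. If $i=0$, they lie in the steps $\infty$ and $-s_{j-1}\neq\infty$ of the $x$-flag. If $i>0$ and $s_{i-1}\ne s_{j-1}$, they again lie in different steps of one flag. If $s_{i-1}=s_{j-1}$, they arise from the separated lines $\ell_{i-1}$ and $\ell_{j-1}$ by the same inclusion-preserving operation. This proves the claim.

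A family of pairwise separated lines has at most $\dim E$ members, so the process stops.
\end{proof}

We call $(s_0,\dots,s_{2r-1})$ the \emph{standard sequence} of $E$. It may be empty. It determines a \emph{standard space} $D$ with basis $t_0,\dots,t_{2r}$, where $t_i$ has the parity of $i$. The differentials of $D$ are
\[
d_{s_i}t_{i+1}=t_i\quad\text{if }s_i>0,\qquad d_{-s_i}t_i=t_{i+1}\quad\text{if }s_i<0,
\]
placed in the $T$-sequence for even $i$ and in the $x$-sequence for odd $i$. Thus $D^x_\infty$ is spanned by $t_0$, and $D^T_\infty$ is spanned by $t_{2r}$.

\begin{prop}\label{prop:standard}
Locally equivalent bispectral spaces have the same standard sequence. Every bispectral space is locally equivalent to its standard space.
\end{prop}

\begin{proof}
Let $f\colon E\to E'$ and $f'\colon E'\to E$ be local maps. Suppose that $f$ carries $\ell_i^\pm$ into $\ell_i'^\pm$ and induces an isomorphism of quotients, and that the same holds for $f'$. This is true for $i=0$. Then $f$ takes an element of $(\ell_i^+\cap F^+_{s_i})\setminus\ell_i^-$ to an element of $(\ell_i'^+\cap F'^+_{s_i})\setminus\ell_i'^-$. So $s_i'\preceq s_i$, and by symmetry $s_i'=s_i$. Since $f$ and $f'$ commute with $\tau_{s_i}$, the hypothesis passes to $i+1$. This proves the first claim.

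For the second, write $F_{s_i}^\pm$ and $F_{-s_i}^\pm$ for the subspaces in the flag used at stage $i$. We choose vectors $e_i$ and linear functionals $\psi_i$, homogeneous of the parity of $i$, by descending induction. They will satisfy
\[
e_i\in\ell_i^+\cap F_{s_i}^+,\qquad \psi_i(\ell_i^-+F_{s_i}^-)=0,\qquad \psi_i(e_i)=1.
\]
For $i=2r$ this is possible by \eqref{eq:minimal}.

Suppose that $e_{i+1}$ and $\psi_{i+1}$ are given. By the definition of $\ell_{i+1}$, there is $e_i\in\ell_i^+\cap F_{s_i}^+$ with $\tau_{s_i}[e_i]=[e_{i+1}]$. Since $\psi_{i+1}$ vanishes on $\ell_{i+1}^-\supseteq F^-_{-s_i}$, the composite $\psi_{i+1}\circ\tau_{s_i}$ defines a functional on $F_{s_i}^+$. It vanishes on $F_{s_i}^-$ and on $\ell_i^-\cap F_{s_i}^+$, and takes the value $1$ on $e_i$. Let $\psi_i$ be an extension of it to $E$ which vanishes on $\ell_i^-$.

Consider the maps
\[
D\to E,\quad t_i\mapsto e_i,\qquad\text{and}\qquad E\to D,\quad e\mapsto\sum_i\psi_i(e)\,t_i.
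\]
The basis $t_i$ is adapted to both flags of $D$. Whenever $t_i$ belongs to the step $s$ of one of them, we have $e_i\in F_s^+$ and $\psi_i(F_s^-)=0$ in the corresponding flag of $E$. So both maps preserve both flags. They commute with the $\tau_s$ by construction. Finally, they are local because $\psi_0(e_0)=1$.
\end{proof}

\subsection{Additivity}

Let $\cF$ be the free abelian group on symbols $[\gamma]$ for $\gamma\in\Gamma_{>0}$, and put $[-\gamma]=-[\gamma]$. Define
\[
\Phi(E)=[s_0]+[s_2]+\dots+[s_{2r-2}]\in\cF.
\]

Suppose that $E$ has an additional grading by an abelian group, compatible with both spectral sequences. Suppose further that the differentials of the $x$-sequence preserve this grading, and that $d_\gamma$ in the $T$-sequence lowers it by an element $\nu(\gamma)$. Set $\nu(-\gamma)=-\nu(\gamma)$. Then all the lines $\ell_i$ are graded, and the degrees of their quotients satisfy
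\begin{equation}\label{eq:degrees}
\deg\ell_{i+1}=\deg\ell_i+\nu(s_i)\quad(i\text{ even}),\qquad \deg\ell_{i+1}=\deg\ell_i\quad(i\text{ odd}).
\end{equation}

\begin{thm}\label{thm:additive}
For bispectral spaces $E$ and $E'$, we have $\Phi(E\otimes E')=\Phi(E)+\Phi(E')$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:standard}, we may replace $E$ and $E'$ by their standard spaces $D$ and $D'$. Grade $D$ by $\cF$, setting $\deg t_0=0$ and
\[
\deg t_{i+1}=\deg t_i+[s_i]\quad(i\text{ even}),\qquad \deg t_{i+1}=\deg t_i\quad(i\text{ odd}).
\]
This is a grading of the above kind with $\nu(\gamma)=[\gamma]$. The space $D^T_\infty$ is one-dimensional and lies in degree $\Phi(E)$. Grade $D'$ in the same way.

By the Leibniz rule, the tensor product grading on $D\otimes D'$ is again of this kind. Its first line has degree $0$, so by \eqref{eq:degrees} its last line has degree $\Phi(D\otimes D')$. On the other hand, the quotient of the last line is a graded subquotient of
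\[
(D\otimes D')^T_\infty=D^T_\infty\otimes D'^{\,T}_\infty,
\]
which is concentrated in degree $\Phi(E)+\Phi(E')$.
\end{proof}

\section{The homomorphism $\Phi$ and the manifolds $Y_n$}\label{sec:phi}

\subsection{Weighted instanton complexes}

The group $\cB$ is torsion-free, so it admits a translation-invariant total order. Fix one, and give
\[
\Gamma=\R\times\cB
\]
the lexicographic order, comparing the real coordinates first.

Fix small disjoint neighborhoods of the components of $\cR(Y)$. For small perturbations, every critical point $\alpha$ lies in one of them, and we call the corresponding component the \emph{component of $\alpha$}. The only critical point with component $\{\theta\}$ is $\theta$. Let $\beta(\alpha)$ be the label of the representation of $\pi_1(Y)$ given by any point of the component of $\alpha$. This is well defined by Lemma~\ref{lem:label}.

Let $A$ be a singular connection on an allowed cobordism with cylindrical ends, asymptotic to critical points. Extend $A$ on each end by a short path from its limit to a flat connection in the component of that limit. Let $\kappa(A)$ be the topological energy $\frac1{8\pi^2}\int\operatorname{tr}(F\wedge F)$ of the result.

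The Chern--Simons functional is locally constant on $\cR(Y)$. So $\kappa(A)$ is well defined, is additive under gluing, and is determined modulo $\frac12\Z$ by the components of the limits. In particular, for a fixed cobordism it takes values in a fixed discrete subset of $\R$. Define the \emph{weight}
\[
\gamma(A)=\Big(\kappa(A),\ \sum_{\alpha\text{ incoming}}\beta(\alpha)-\sum_{\alpha\text{ outgoing}}\beta(\alpha)\Big)\in\Gamma .
\]

The following compactness argument is the one used in \cite{Dae,NST,DS1} to produce flat connections on cobordisms. It applies in particular to $\R\times Y$.

\begin{lem}\label{lem:flat}
Fix an allowed cobordism $(W,S)$ and a metric. If the perturbations are sufficiently small, then every perturbed instanton $A$ has $\kappa(A)\ge0$. If $\kappa(A)=0$, there is a flat singular connection on $(W,S)$ whose restriction to each boundary component lies in the component of the corresponding limit of $A$. Consequently $\gamma(A)\ge0$ for every $A$.
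\end{lem}

\begin{proof}
Let $A_j$ be instantons with $\kappa(A_j)\le0$, for a sequence of perturbations tending to zero. It suffices to show that the conclusion holds for some $A_j$.

Up to an error tending to zero, the energy identity expresses $\kappa(A_j)$ as a sum of two non-negative terms. The first is a multiple of $\|F_{A_j}\|_{L^2}^2$ over the compact manifold $W$. The second is the total drop of the perturbed Chern--Simons functional along the ends. By discreteness, $\kappa(A_j)=0$ for large $j$, and both terms tend to zero.

The second term controls the $L^2$ norm of the perturbed gradient along the ends, and the perturbations tend to zero uniformly. Hence the curvature of $A_j$ tends to zero in $L^2$ on $W$, and uniformly on all bands $[t,t+1]\times Y$ in the ends. By Uhlenbeck compactness in the singular setting \cite{KM}, a subsequence converges on compact sets, modulo gauge, to a flat connection.

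For the same reason, when $j$ is large the restriction of $A_j$ to every slice $\{t\}\times Y$ lies in one of the chosen neighborhoods. These are disjoint, so along each end the neighborhood is independent of $t$. The flat connection therefore has the required restrictions.

Finally, if $\kappa(A)=0$ then the second coordinate of $\gamma(A)$ vanishes by Lemma~\ref{lem:label}(3).
\end{proof}

Multiply the contribution of each instanton $A$ to $\widetilde d$ and $\widetilde\lambda$ by $T^{\gamma(A)}$. This weight differs from the topological energy only by terms depending on the limits, and these terms cancel under gluing. So the identities of Theorem~\ref{thm:DS} persist. By Lemma~\ref{lem:flat}, we obtain a free complex $(\mathbf C(Y),\partial)$ over $\Lambda_\Gamma$, with an action of $\chi$, and chain maps over $\Lambda_\Gamma$ which commute with $\chi$.

Give the generators associated to $\alpha$ degree $\beta(\alpha)$, and give $T^{(\kappa,b)}$ degree $b$. Then $\partial$, $\chi$ and the cobordism maps all preserve this $\cB$-grading, which we again call the label.

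Let $(\overline{\mathbf C}(Y),\overline\partial)$ be the reduction modulo $\frm$, and put
\[
E(Y)=H_*(\overline{\mathbf C}(Y),\overline\partial).
\]
Lemma~\ref{lem:bockstein} gives two spectral sequences on $E(Y)$. The $T$-sequence is that of $\mathbf C(Y)$. The $x$-sequence is that of the complex
\[
\big(\overline{\mathbf C}(Y)\otimes\Bbbk[x],\ \overline\partial+x\chi\big)
\]
over $\Bbbk[x]=\Lambda_\Z$. Both are compatible with labels, by the description in Lemma~\ref{lem:bockstein}. The differential $d_{(\kappa,b)}$ lowers labels by $b$, and the $x$-differentials preserve them.

\begin{lem}\label{lem:local}
For sufficiently small perturbations, $E(Y)$ is a bispectral space, and $E(Y)^x_\infty$ is spanned by $\theta$. An allowed cobordism induces a label-preserving local map between the tensor products of the spaces associated to its ends.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:flat} applied to the cylinder, every instanton between $\theta$ and an irreducible critical point has $\kappa>0$. Hence $\overline{\mathbf C}(Y)$ is the direct sum of $\Bbbk\theta$ and $C\oplus C[1]$, compatibly with $\overline\partial$ and $\chi$.

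On the second summand, the rank of $\chi$ is half the dimension. The rank of $\overline\partial+x\chi$ over $\Bbbk(x)$ is at least as large, so this summand is acyclic over $\Bbbk(x)$. Therefore $E(Y)^x_\infty=\Bbbk\theta$.

A cobordism map induces a morphism of both spectral sequences by Lemma~\ref{lem:bockstein}. On $E^x_\infty$ it is given by the entry between the reducible generators, which is $1$.
\end{proof}

Apply Lemma~\ref{lem:local} to the product cobordism, and use Proposition~\ref{prop:standard}. We find that the standard sequence of $E(Y)$ is the same for all sufficiently small perturbations, and does not depend on the metric. We write
\[
\Phi(Y)=\Phi(E(Y))=\sum_{\gamma>0}\varphi_\gamma(Y)[\gamma],\qquad
\mathbf b(Y)=\sum_{(\kappa,b)>0}\varphi_{(\kappa,b)}(Y)\,b\in\cB.
\]
Each argument below involves only finitely many cobordisms, so we may always assume that the perturbations are small enough.

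\begin{thm}\label{thm:phi}
The maps $\Phi\colon\Theta^3_\Z\to\cF$ and $\mathbf b\colon\Theta^3_\Z\to\cB$ are homomorphisms. Moreover:
\begin{enumerate}
\item if $\varphi_{(\kappa,b)}(Y)\ne0$, then $|b|\le2\Vol(Y)$;
\item $\mathbf b(Y)$ is the label of the last line $\ell_{2r}$ of $E(Y)$, and $|\mathbf b(Y)|\le\Vol(Y)$.
\end{enumerate}
\end{thm}

\begin{proof}
A homology cobordism gives local maps in both directions, so $\Phi$ is an invariant of homology cobordism. The two connected sum cobordisms show that $E(Y\#Y')$ is locally equivalent to $E(Y)\otimes E(Y')$. Additivity now follows from Theorem~\ref{thm:additive}.

Every label occurring in $E(Y)$ is the label of a representation of $\pi_1(Y)$, and so has norm at most $\Vol(Y)$. Apply \eqref{eq:degrees} with $\nu(\kappa,b)=b$. For even $i<2r$, the second coordinate of $s_i$ is a difference of two such labels, which gives (1). Since $\ell_0$ has label $0$, the sum of these coordinates is the label of $\ell_{2r}$, which gives (2).
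\end{proof}

\subsection{The standard sequence of $Y_n$}

We begin with the Poincar\'e sphere.

\begin{lem}\label{lem:poincare}
In the $T$-sequence of $E(\Sigma)$, the class $\theta$ lies in $B_\infty$.
\end{lem}

\begin{proof}
All labels vanish, since $\Vol(\Sigma)=0$. There are two irreducible flat $\SU(2)$ connections on $\Sigma$, both non-degenerate. They are joined to the trivial connection by paths whose energy and index are $(\frac1{120},1)$ and $(\frac{49}{120},5)$ respectively \cite{FS,Dae}. Thus $\cR(\Sigma)$ consists of $\theta$ and two Morse--Bott 2-spheres.

Graft the flat reducible of $(S^3,O)$ into one of these paths. This gives a singular path of the same energy, from a point of the corresponding sphere to $\theta$. Its index, with exponential decay at both ends, is also unchanged. Indeed, in the Atiyah--Patodi--Singer formula the $\rho$-invariants are additive under connected sum, and the sum of $h^0+h^1$ over the two ends is $0+3$ before grafting and $2+1$ afterwards.

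Starting instead from a nearby perturbed critical point $\alpha$ raises the index by the Morse index $j(\alpha)\in\{0,1,2\}$ of $\alpha$ in the directions of the sphere. Changing the homotopy class of the path changes the energy and index by a multiple of $(\frac12,4)$. So for the paths from $\alpha$ to $\theta$, the pair $(\kappa,\text{index})$ takes the values
\[
\Big(\tfrac1{120}+\tfrac k2,\ 1+j(\alpha)+4k\Big)\qquad\text{or}\qquad\Big(\tfrac{49}{120}+\tfrac k2,\ 5+j(\alpha)+4k\Big),\qquad k\in\Z,
\]
according as $\alpha$ is near the first or the second sphere.

By \eqref{eq:delta}, there is a critical point $\alpha$ with $\delta_1\alpha\ne0$. The instantons counted here have index $1$ and $\kappa\ge0$. Hence $\alpha$ is near the first sphere, $j(\alpha)=0$, and $\kappa=\frac1{120}$.

The other terms of $\partial\alpha$ count instantons of index $1$ or $2$ from $\alpha$ to irreducible critical points $\alpha'$. If $\alpha'$ is near the second sphere, then $\kappa\equiv-\frac{48}{120}\pmod{\frac12}$, so $\kappa\ge\frac1{10}$. If $\alpha'$ is near the first sphere, then $\kappa\in\frac12\Z$. In that case $\kappa\neq0$, since otherwise the index would be $-j(\alpha')\le0$. Therefore
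\[
\partial\alpha=T^{(1/120,\,0)}(c\,\theta+y)
\]
with $c\in\Bbbk$ non-zero and $y\in\frm\,\mathbf C(\Sigma)$. The claim follows from Lemma~\ref{lem:bockstein}.
\end{proof}

Fix $0<\epsilon<w$, and let $N$ be as in Proposition~\ref{prop:gap}.

\begin{prop}\label{prop:Yn}
There are distinct elements $\gamma_n=(\kappa_n,b_n)\in\Gamma_{>0}$, indexed by the positive multiples $n$ of $N$, such that
\[
w-\epsilon<|b_n|\le w\qquad\text{and}\qquad
\varphi_{\gamma_m}(Y_n)=\begin{cases}1&m=n,\\0&m\ne n.\end{cases}
\]
Furthermore, $|\mathbf b(Y_n)|>w-\epsilon$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:gap}(1), irreducible representations of $\pi_1(Y_n)$ have non-zero labels. So the part of $E(Y_n)$ with label $0$ is spanned by $\theta$. The line $\ell_0$ has label $0$, and hence $s_0$ is the least index $s$ for which $\theta$ lies in the subspace $F_s^+$ of the $T$-flag.

Lemmas~\ref{lem:cobordisms} and~\ref{lem:local} give a label-preserving local map $E(\Sigma)\to E(Y_n)$. It must send $\theta$ to a non-zero multiple of $\theta$. By Lemma~\ref{lem:poincare}, $\theta$ therefore lies in $B_\infty$ in the $T$-sequence of $E(Y_n)$. Thus $s_0$ is a positive element of $\Gamma$, which we name $\gamma_n=(\kappa_n,b_n)$.

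For odd $i$ the line $\ell_i$ is odd, so its label is that of an irreducible representation. By \eqref{eq:degrees}, the same is then true of every $\ell_i$ with $i\ge1$. The label of $\ell_1$ is $b_n$, and the label of $\ell_{2r}$ is $\mathbf b(Y_n)$. Proposition~\ref{prop:gap}(1) gives the stated bounds for both.

For even $i$ with $2\le i<2r$, the second coordinate of $s_i$ is a difference of labels of two irreducible representations. By Proposition~\ref{prop:gap}(2), it is either zero or of norm greater than $2w-\epsilon>w$. So no such $s_i$ is equal to any $\pm\gamma_m$. It follows that $\varphi_{\gamma_m}(Y_n)$ is $1$ if $\gamma_m=\gamma_n$, and is $0$ otherwise.

It remains to show that the $\gamma_n$ are distinct. We adapt the proof of the strict inequality for $r_0$ in \cite{NST}. Let $m<n$, and let $f\colon E(Y_m)\to E(Y_n)$ be induced by the simply connected cobordism of Lemma~\ref{lem:cobordisms}. Only instantons with $\kappa=0$ contribute to $f$. By Lemma~\ref{lem:flat} and simple connectivity, both limits of such an instanton are $\theta$. Hence $f(\theta)=\theta$, and $f$ vanishes in all non-zero labels.

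In $E(Y_m)$ we have $d_{\gamma_m}[e]=[\theta]$ for some $e$ of label $b_m\ne0$. Applying $f$ shows that $\theta$ is already zero on the page $\gamma_m$ of $E(Y_n)$. Therefore $\gamma_n<\gamma_m$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Choose $\epsilon$ with $0<\epsilon<w-2V$, and let $N$ and $\gamma_n$ be as in Proposition~\ref{prop:Yn}. The $\gamma_n$ are distinct and each $\Phi(Y)$ is a finite sum. So the $\varphi_{\gamma_n}$ define a homomorphism
\[
\varphi\colon\Theta^3_\Z\to\bigoplus_{n\in N\Z_{>0}}\Z.
\]
If $\Vol(Y)\le V$, then $2\Vol(Y)<w-\epsilon<|b_n|$ for all $n$, and so $\varphi(Y)=0$ by Theorem~\ref{thm:phi}(1). Hence $\varphi$ vanishes on $\Theta_V$, and descends to $\Theta^3_\Z/H$ for every $H\subseteq\Theta_V$.

By Proposition~\ref{prop:Yn}, $\varphi$ sends the classes $[Y_n]$ to the standard basis. They therefore freely span a complement to the kernel of $\varphi$ in $\Theta^3_\Z/H$.
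\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
We may assume that $\epsilon<w$. Take $N$ as in Proposition~\ref{prop:Yn}. By Theorem~\ref{thm:phi}(2), the homomorphism $\mathbf b$ vanishes on $\Theta_G$. So if $Y$ represents $k[Y_n]$ modulo $\Theta_G$, then
\[
\Vol(Y)\ge|\mathbf b(Y)|=|k|\,|\mathbf b(Y_n)|\ge|k|(w-\epsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:knots}, there is an admissible knot $K$ with $\Vol(K)>2V$. Apply Theorem~\ref{thm:explicit} to $K$.
\end{proof}

\end{document}
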